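\documentclass[12pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsthm, amssymb, mathtools}

\newcommand{\Rs}{\mathbb{R}}
\newcommand{\Cl}{\mathcal{C}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\fw}{\mathfrak{w}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}
\DeclarePairedDelimiter\japan{\langle}{\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Adapted Weights for Calder\'on's Problem\\ Below One Derivative}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Calder\'on's problem asks whether voltages and currents measured on the boundary of a body determine its conductivity. In $\Rs^d$, for every $d\ge3$, we show that they do when the conductivity lies in $W^{s,p}(\Omega)$ and $\max\{\frac dp,\frac12+\frac{3(d-2)}{4p}\}<s<1$. Earlier results valid in all dimensions require either a full derivative or $s>\sqrt3-1+\frac dp$. The main new ingredient is a Carleman estimate for the ultrahyperbolic equation satisfied by a mixed Green kernel, with weights adapted to the places where the conductivity is rough.
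\end{abstract}

\section{Introduction}

An electrical impedance scan applies voltages to the surface of a body, records the resulting currents, and tries to infer the conductivity inside. Calder\'on \cite{Cal} asked whether these measurements carry enough information for the task.

Let $\Omega\subset\Rs^d$ be a bounded Lipschitz domain, and let $\gamma\in L^\infty(\Omega)$ satisfy $\gamma\ge c>0$. A voltage $f\in H^{1/2}(\partial\Omega)$ produces the potential $u\in H^1(\Omega)$ given by
\begin{equation*}
L_\gamma u:=\dv(\gamma\nabla u)=0,\qquad u|_{\partial\Omega}=f.
\end{equation*}
The measurements are encoded in the Dirichlet-to-Neumann map,
\begin{equation*}
\langle\Lambda_\gamma f,v|_{\partial\Omega}\rangle:=\int_\Omega\gamma\nabla u\cdot\nabla\bar v\qquad\text{for } v\in H^1(\Omega),
\end{equation*}
and the question is how much regularity makes $\gamma\mapsto\Lambda_\gamma$ injective.

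In the plane none is needed, by the theorem of Astala and P\"aiv\"arinta \cite{AP}. For $d\ge3$, Sylvester and Uhlmann \cite{SU} proved uniqueness for smooth conductivities by means of exponentially growing solutions. The requirement was lowered to about $3/2$ derivatives in \cite{Br1,PPU,BT}, to $C^1$ by Haberman and Tataru \cite{HT}, and to Lipschitz continuity by Caro and Rogers \cite{CR}. Haberman \cite{Hab} reached $W^{1,d}$ for $d=3,4$. For $d\ge5$, bilinear restriction estimates were brought in by Ham, Kwon and Lee \cite{HKL}. Ponce-Vanegas \cite{PV} then obtained uniqueness in $W^{s,p}$ for $s>1+\frac{d-5}{2p}$ and $d\le p<\infty$, with an additional boundary hypothesis if $d\ge7$.

Recently Chen, Jiang, Liu and Tao went much further, by averaging trace norms.

\begin{theorem}[Chen, Jiang, Liu and Tao \cite{CJLT1,CJLT2}]\label{thm:known}
For $d\ge3$, uniqueness holds for uniformly elliptic conductivities in $W^{1,2}(\Omega)$. It also holds in $W^{s,p}(\Omega)$ when $\sqrt3-1+\frac dp<s<1$.
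\end{theorem}

More is known for $d=3$. M.~Liu \cite{Liu} treats H\"older exponents above $0.8147$. The versions of \cite{CJLT2} announce the range $s>\frac{11}{16}+\frac3p$, and give a further range which at $p=3$ begins at $s\approx0.842$. On the negative side, uniqueness fails for bounded measurable conductivities \cite{OAI}, and even in $W^{1,p}$ for $p<2$ \cite{Sharp}.

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $d\ge3$, let $\Omega\subset\Rs^d$ be a bounded Lipschitz domain, and suppose that $1<p<\infty$ and
\begin{equation}\label{eq:range}
\max\Big\{\frac dp,\ \frac12+\frac{3(d-2)}{4p}\Big\}<s<1.
\end{equation}
If $\gamma_1,\gamma_2\in W^{s,p}(\Omega)$ and $\gamma_1,\gamma_2\ge c>0$, then
\begin{equation*}
\Lambda_{\gamma_1}=\Lambda_{\gamma_2}\enspace\text{ implies }\enspace\gamma_1=\gamma_2.
\end{equation*}
\end{theorem}

Both terms of the threshold $\sqrt3-1+\frac dp$ are thus lowered. If $\frac{2d}{d+6}\le s<1$, then \eqref{eq:range} reduces to $sp>d$. So we cover everything above the scaling line $sp=d$ once $s\ge\frac23$, $\frac45$ and $\frac{10}{11}$ in dimensions $3$, $4$ and $5$ respectively. In these cases the H\"older exponent of $\gamma$ may be arbitrarily small.

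Theorem~\ref{thm:main} contains the uniqueness theorems of \cite{PV} for all $d\ge5$, without the boundary hypothesis. Indeed, the spaces considered there embed into $W^{1,q}$ for some $q>\frac{2d^2}{d+5}\ge\max\{d,\frac32(d-2)\}$. It does not contain the $W^{1,2}$ theorem, nor any other result with $sp\le d$. We say what remains open at the end of Section~\ref{sec:local}.

\subsection{The Mixed Green Kernel}

We fix $s$ and $p$ as in \eqref{eq:range}; in particular $p>d$. A conductivity on $\Rs^d$ is \emph{normalized} if $\gamma=e^{2a}$, where $a\in W^{s,p}(\Rs^d)$ is real and supported in the unit ball $B_1$. Such a $\gamma$ is H\"older continuous.

We do not construct solutions with prescribed asymptotics. It is enough to have an estimate for linear weights with a subexponential loss.

\begin{theorem}[Subexponential Carleman Estimate]\label{thm:carleman}
There is $\rho\in(0,1)$ such that, if $\gamma$ is normalized, then
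\begin{equation*}
\norm{e^{y\cdot x}u}_{H^1}\le C_\gamma\, e^{\abs{y}^\rho}\norm{e^{y\cdot x}L_\gamma u}_{H^{-1}}
\end{equation*}
for every $y\in\Rs^d$ and every $u\in H^1(\Rs^d)$ supported in $\overline{B}_2$.
\end{theorem}

Given two normalized conductivities, we write $L_i=L_{\gamma_i}$, and we let $G_i$ be the Green function of $-L_i$ in $\Rs^d$. It is symmetric and comparable to $\abs{x-x'}^{2-d}$; see \cite{LSW}.

\begin{definition}
A \emph{mixed kernel} is a continuous real function $K(x,x')$ on $\{x\ne x'\}$ such that:
\begin{itemize}
\item $K$ is an $L_1$-solution in $x$ and an $L_2$-solution in $x'$;
\item $K=G_2$ if $\abs x>1$, and $K=G_1$ if $\abs{x'}>1$.
\end{itemize}
It has \emph{finite order} if $\abs{K}\le\exp(C\abs{x-x'}^{-\beta})$ for $\abs{x-x'}\le1$ and some $\beta\ge1$.
\end{definition}

When the boundary data agree, Theorem~\ref{thm:carleman} yields a mixed kernel of finite order, by an argument modeled on Hartogs' extension theorem. Mixed Green kernels also appear, for $d=3$, in \cite{CJLT2}. The heart of our proof is that the singularity of $K$ is in fact mild.

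\begin{theorem}[Polynomial Growth]\label{thm:growth}
If $K$ is a mixed kernel of finite order, then there is $J$ such that $\abs{K(x,x')}\le C\abs{x-x'}^{-J}$ for $\abs{x-x'}\le1$.
\end{theorem}

Theorems~\ref{thm:carleman} and~\ref{thm:growth} both come from a single local estimate in $\Rs^{2d}$, built on the operator $\Delta_x-\Delta_{x'}$. Several of its ingredients are borrowed. Norms defined by the conjugated symbol are due to Haberman and Tataru \cite{HT}, and Haberman \cite{Hab} combined them with the Tomas--Stein inequality. Caro and Rogers \cite{CR} passed from an $L^2$ Carleman estimate to such norms by commuting with a multiplier. Smoothing $\gamma$ before the Liouville transform goes back to \cite{PPU}. Choosing the weight according to the solution or to the coefficients is an idea of Wolff \cite{Wol} and of Koch and Tataru \cite{KT}. Unique continuation for $C^{1/2}$ conductivities was proved in \cite{Liu}.

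Notation is collected at the end of the paper.

\section{Outline of the Proof}\label{sec:outline}

In this section we deduce Theorem~\ref{thm:main} from Theorems~\ref{thm:carleman} and~\ref{thm:growth}. We use freely the maximum principle, the inequalities of Caccioppoli and Harnack, and the local boundedness and H\"older continuity of solutions \cite[Ch.~8]{GT}.

Suppose that $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$. By a theorem of Brown \cite{Br2}, continuous conductivities with the same data agree on $\partial\Omega$. Since $\frac1p<s<1$, the extension by zero of $\log\gamma_1-\log\gamma_2$ then lies in $W^{s,p}(\Rs^d)$; see \cite[\S1.4.4 and \S1.5.1]{Gri}. After extending and dilating, we may therefore assume that $\overline\Omega\subset B_1$, and that $\gamma_1$ and $\gamma_2$ are normalized and agree outside $\Omega$.

If $L_2u=0$ near $\overline\Omega$, let $Tu$ be the function obtained by replacing $u$, inside $\Omega$, with the $L_1$-solution that has the same trace. Equality of the data means that $L_1Tu=0$ near $\overline\Omega$. In particular $TG_2(\cdot,x')=G_1(\cdot,x')$ for $\abs{x'}>1$, so
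\begin{equation}\label{eq:exterior}
G_1(x,x')=G_2(x,x')\qquad\text{for }\abs x,\abs{x'}>1.
\end{equation}

\begin{lemma}\label{lem:ucp}
Let $\gamma$ be normalized. If $L_\gamma u=0$ in a connected open set, and $u$ vanishes on a nonempty open subset, then $u=0$.
\end{lemma}
\begin{proof}
Otherwise $u$ vanishes on a ball whose boundary meets the support of $u$ at a point of the open set. After a similarity, the ball is $B_1$ and the point is $e_1$. Near $e_1$, the function $\tilde u(x)=u(x/\abs x^2)$ is supported in $\overline B_1$ and solves the equation with conductivity $\tilde\gamma(x)=\abs x^{4-2d}\gamma(x/\abs x^2)$. We cut off $\log\tilde\gamma$ away from $e_1$, so that a translate of Theorem~\ref{thm:carleman} applies.

Let $\chi$ be a cutoff with small support, equal to one near $e_1$. By the strict convexity of the ball, $L_{\tilde\gamma}(\chi\tilde u)$ is supported in $\{x_1\le1-c\}$ for some $c>0$. Taking $y=te_1$ and $t\to\infty$ shows that $\chi\tilde u=0$ in $\{x_1>1-c\}$, a contradiction.
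\end{proof}

\begin{lemma}\label{lem:existence}
There is a mixed kernel of finite order.
\end{lemma}
\begin{proof}
Fix a unit vector $\theta$, and numbers $t\in\Rs$ and $0<r\le1$. We first construct $K$ on $\Pi\times\Pi'$, where $\Pi=\{x\cdot\theta<t-r\}$ and $\Pi'=\{x'\cdot\theta>t+r\}$. If $\abs t>2$, then $G_1$ or $G_2$ will do, so assume $\abs t\le2$.

By Theorem~\ref{thm:carleman} and duality, for each $y$ there is a linear map $\mathcal G_y$ such that $L_2\mathcal G_yg=g$ in $B_2$ and
\begin{equation*}
\norm{e^{-y\cdot x}\mathcal G_yg}_{H^1(B_2)}\le Ce^{\abs y^\rho}\norm{e^{-y\cdot x}g}_{H^{-1}(B_2)}.
\end{equation*}
If $L_2u=0$ in $B_2$, then $Tu-u$ is supported in $\overline\Omega$ and $L_1(Tu-u)=(L_2-L_1)u$. Hence the same theorem gives
\begin{equation*}
\norm{e^{-y\cdot x}Tu}_{H^1(B_2)}\le C\japan y^2e^{\abs y^\rho}\norm{e^{-y\cdot x}u}_{H^1(B_2)}.
\end{equation*}

Let $\chi$ be a smooth cutoff that equals $1$ for $x\cdot\theta\le t$ and $0$ for $x\cdot\theta\ge t+\frac r2$. For $x'\in\Pi'$ set $v_0=\chi G_2(\cdot,x')$, and $v_k=\mathcal G_{k\theta}L_2v_0$ for $k\ge1$. The differences $u_k=v_k-v_{k+1}$ are $L_2$-solutions in $B_2$. Since $L_2v_0$ is supported in $\{x\cdot\theta\ge t\}$, we have
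\begin{equation*}
\norm{e^{-k(x\cdot\theta-t)}v_k}_{H^1(B_2)}+\norm{e^{-k(x\cdot\theta-t)}Tu_k}_{H^1(B_2)}\le Cr^{-C}e^{3k^\rho}.
\end{equation*}
Therefore $K(\cdot,x'):=\sum_{k\ge0}Tu_k$ converges in $H^1(B_2\cap\{x\cdot\theta<t-\frac r2\})$ to an $L_1$-solution of norm at most $\exp(Cr^{-\beta})$, where $\beta=\max\{1,\frac\rho{1-\rho}\}$. Outside $\Omega$ the series telescopes to $G_2(\cdot,x')$, and we use this formula to extend $K(\cdot,x')$ to all of $\Pi$.

Local boundedness gives $\abs K\le\exp(Cr^{-\beta})$ on $\Pi\times\Pi'$. It also shows that, for $x\in\Pi\cap B_{3/2}$, the value $K(x,x')$ is a fixed bounded functional of $v_0\in H^1(B_2)$. Thus $K(x,\cdot)$ is the $G_2$-potential of an element of $H^{-1}$ supported away from $\Pi'$, and it is an $L_2$-solution in $\Pi'$. The H\"older estimate in each variable makes $K$ jointly continuous.

A nonempty intersection of two open half-spaces is connected and unbounded. By Lemma~\ref{lem:ucp}, the kernels built from different $(\theta,t,r)$ therefore agree where both are defined. By the same lemma and \eqref{eq:exterior}, $K=G_1$ for $\abs{x'}>1$. Finally, every pair $x\ne x'$ lies in some $\Pi\times\Pi'$ with $r=\frac14\min\{1,\abs{x-x'}\}$.
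\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $K$ be the kernel of Lemma~\ref{lem:existence}. If $L_2u=0$ near $x$, define
\begin{equation*}
\mathcal Tu(x):=\int\gamma_2\nabla\chi\cdot\big(u\nabla_{x'}K(x,x')-K(x,x')\nabla u\big)\,dx',
\end{equation*}
where $\chi$ is a cutoff with small support, equal to one near $x$. The result does not depend on $\chi$. By Caccioppoli's inequality and the Hahn--Banach theorem, $\mathcal Tu$ is locally the integral of $K(\cdot,x')$ against a measure in $x'$, so it is an $L_1$-solution. By Green's formula, $\mathcal Tu(x)=u(x)$ for $\abs x>1$.

Exchanging the two variables, we get an operator $\mathcal S$ from $L_1$-solutions to $L_2$-solutions with the same properties. Lemma~\ref{lem:ucp} then gives, for every $x_0$,
\begin{equation}\label{eq:inverse}
\mathcal S\mathcal TG_2(\cdot,x_0)=G_2(\cdot,x_0)\quad\text{in }\Rs^d\setminus\{x_0\}.
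\end{equation}

Let $\Kk(r)=\sup_{\abs{x-x'}=r}\abs K$. Comparison with $G_1$ shows that
\begin{equation}\label{eq:decay}
\abs{K(x,x')}\le Cr^{d-2}\Kk(r)\abs{x-x'}^{2-d}\qquad\text{for }\abs{x-x'}\ge r.
\end{equation}
We claim that $r^{d-2}\Kk(r)$ is bounded. If it is not, then by \eqref{eq:decay} it tends to infinity as $r\to0$. By Theorem~\ref{thm:growth} we can choose $r_n\to0$ such that $r^J\Kk(r)\le2r_n^J\Kk(r_n)$ for $r\le r_n$. Choose $x_n$ such that $\abs{K(x_n,\cdot)}\ge\frac12\Kk(r_n)$ somewhere on $\partial B(x_n,r_n)$, and set
\begin{equation*}
K_n(x,x')=\Kk(r_n)^{-1}K(x_n+r_nx,x_n+r_nx').
\end{equation*}
Along a subsequence, the rescaled conductivities converge locally uniformly to constants, and $K_n\to K_\infty$ locally uniformly off the diagonal. The limit is nonzero and harmonic in each variable, and
\begin{equation*}
\abs{K_\infty}\le C\max\{\abs{x-x'}^{-J},\abs{x-x'}^{2-d}\}.
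\end{equation*}

Let $E$ be the fundamental solution of $-\Delta$. Expanding in spherical harmonics, we find
\begin{equation*}
K_\infty(x,x')=(H(x,\nabla)E)(x-x')=(H'(x',\nabla)E)(x'-x).
\end{equation*}
Here $H(x,\cdot)$ and $H'(x',\cdot)$ are harmonic polynomials of bounded degree. Their coefficients are real analytic, because $K_\infty$ is. Up to positive constants, the operators $\mathcal T_\infty$ and $\mathcal S_\infty$ defined by $K_\infty$ are the differential operators $H(x,\nabla)$ and $H'(x,\nabla)$.

Fix $x_0$, and let $u_n=r_n^{d-2}G_2(x_n+r_n\cdot,x_n+r_nx_0)$. A subsequence converges to a positive multiple of $E(\cdot-x_0)$. For the operators defined by $K_n$, the identity \eqref{eq:inverse} reads
\begin{equation*}
\mathcal S_n\mathcal T_nu_n=(r_n^{d-2}\Kk(r_n))^{-2}u_n.
\end{equation*}
Locally uniform convergence of solutions implies weak convergence of their gradients, so we may pass to the limit first in $\mathcal T_n$ and then in $\mathcal S_n$. We get $\mathcal S_\infty\mathcal T_\infty E(\cdot-x_0)=0$ away from $x_0$.

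Since $x_0$ is arbitrary, the polynomial $\xi\cdot\xi$ divides the symbol of $\mathcal S_\infty\mathcal T_\infty$ at every $x$. It therefore divides the product of the top-degree parts of $H$ and $H'$. But $\xi\cdot\xi$ is irreducible for $d\ge3$, and it divides no nonzero harmonic polynomial. So at each $x$ one of the two top-degree parts vanishes, and by analyticity one of them vanishes identically. This contradiction proves the claim.

Thus $\abs K\le CG_1$. Fix $x'$, let $c(x')=\inf_xK/G_1$, and let $v=K-c(x')G_1\ge0$. By Harnack's inequality, $\sup v/G_1\le C\inf v/G_1$ on each sphere centered at $x'$, with a uniform constant. By the maximum principle the same holds on the exterior of the sphere. Shrinking the sphere, we get $v=0$.

Now $c=\mathcal S1$ is an $L_2$-solution in $\Rs^d$ that equals one outside $\overline B_1$, so $c=1$ and $K=G_1$. In the same way $K=G_2$. Hence $L_1=L_2$ as operators from $\dot H^1$ to $\dot H^{-1}$. Testing on $e^{i\xi\cdot x}\varphi$, with $\varphi\in C_c^\infty$ and $\abs\xi\to\infty$, we conclude that $\gamma_1=\gamma_2$.
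\end{proof}

\section{Estimates for the Mixed Kernel}\label{sec:kernel}

In this section we prove Theorems~\ref{thm:carleman} and~\ref{thm:growth}, assuming a local estimate that is proved in Section~\ref{sec:local}.

Let $\gamma_i=e^{2a_i}$ be normalized, and let $\tau$ be large. We dilate space, replacing $a_i$ by $a_i(\cdot/\tau)$ without changing its name. Fix a radial $\varphi\in C_c^\infty(B_1)$ with integral one, and set
\begin{equation*}
a_i^\flat=\varphi*a_i,\qquad a_i^\sharp=a_i-a_i^\flat=\dv F_i,\qquad F_i=\nabla(E*\varphi-E)*a_i.
\end{equation*}
The last kernel is integrable, odd and supported in $B_1$. We measure roughness by
\begin{equation*}
W:=\sum_{i=1,2}\big(\abs{a_i^\sharp}+\abs{F_i}+\abs{\nabla a_i^\flat}+\abs{\Delta a_i^\flat}\big).
\end{equation*}
Each term is an integral of differences $a_i(x-h)-a_i(x)$ over $\abs h\le1$. Hence $W$ is supported in $B_{2\tau}$, and
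\begin{equation}\label{eq:W}
\norm W_p+\norm W_\infty\le C\tau^{\frac dp-s}.
\end{equation}

We write $X=(x,x')\in\Rs^{2d}$, with dual variable $\Xi=(\xi,\xi')$. We also use the coordinates
\begin{equation*}
z=\tfrac12(x+x'),\quad w=\tfrac12(x-x'),\qquad\kappa=\xi+\xi',\quad\eta=\xi-\xi',
\end{equation*}
in which $\Delta_x-\Delta_{x'}=\nabla_z\cdot\nabla_w$. Our weights have the form
\begin{equation*}
\Phi(X)=\phi(x-x')+\psi(x)+\psi(x').
\end{equation*}
The local frequency is $\ell=\abs{\nabla\phi}$. Two further positive functions $\mu\le\nu$ of $X$ will measure the curvature of the weight. They define the \emph{cells}
\begin{equation*}
\Cl_R(X_0)=\{X\mid\mu(X_0)^2\abs{z-z_0}^2+\nu(X_0)^2\abs{w-w_0}^2\le R^2\}.
\end{equation*}
We let $\chi_R^{X_0}$ be a fixed bump function, rescaled so that it equals one on $\Cl_R(X_0)$ and is supported in the interior of $\Cl_{2R}(X_0)$.

Let $y_1=\nabla_x\Phi$, $y_2=\nabla_{x'}\Phi$, $\ell$, $\mu$ and $\nu$ be evaluated at $X_0$. For a large constant $Z$ we define the symbols
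\begin{gather*}
p_1=(i\xi-y_1)\cdot(i\xi-y_1),\qquad p_2=(i\xi'-y_2)\cdot(i\xi'-y_2),\qquad p_\pm=p_1\pm p_2,\\
\lambda=\frac\mu\nu+\min\Big\{\frac{\abs\kappa}\ell,1\Big\},\qquad\Theta_{X_0}=\abs{p_-}+\lambda\,(Z\nu\ell+\abs{p_+}).
\end{gather*}
Given a function $U(x,x')$, on which $L_1$ acts in $x$ and $L_2$ acts in $x'$, we set
\begin{gather*}
V=e^{\Phi+a_1^\flat(x)+a_2^\flat(x')}U,\qquad\Nn(X_0)=\norm{\Theta_{X_0}^{1/2}(\chi_R^{X_0}V)}_2,\\
Y_1=e^{\Phi-a_1^\flat(x)+a_2^\flat(x')}L_1U,\qquad Y_2=e^{\Phi+a_1^\flat(x)-a_2^\flat(x')}L_2U.
\end{gather*}
The Tomas--Stein inequality will enter through the quantity
\begin{equation*}
\Gamma(\mu,\nu)=\max\{\nu^{\vartheta-1},\ \mu^{\vartheta-\frac12}\nu^{-\frac12}\},\qquad\vartheta=\frac{d+2}{2p}<1.
\end{equation*}

\begin{definition}[Admissible Points]
Fix constants $A$, $R$ and $\varepsilon$. Suppose that on $\Cl_{8R}(X_0)$ the functions $\ell,\mu,\nu$ stay within a factor $2$ of their values at $X_0$. Dilate space so that $\ell(X_0)=1$, keeping the splitting $a_i=a_i^\flat+\dv F_i$ and recomputing $W$. Let $\mu$ and $\nu$ now denote the dilated values at $X_0$. We say that $X_0$ is \emph{admissible} if the following conditions hold on $\Cl_{8R}(X_0)$, with $\psi$ evaluated at both $x$ and $x'$.
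\begin{itemize}
\item[(A1)] $\nu\le\varepsilon$ and $\abs{\nabla\psi}\le\varepsilon\mu/\nu$.
\item[(A2)] $\abs{\nabla^2\psi}\le A\mu^2$ and $\abs{\nabla^2\phi}\le A\nu^2$. For $3\le k\le d+30$, $\abs{\nabla^k\psi}\le\varepsilon\mu^k$ and $\abs{\nabla^k\phi}\le\varepsilon\nu^k$.
\item[(A3)] For all $2$-planes $\pi$ and $\pi'$, the traces $\tr_\pi\nabla^2\psi(x_0)$ and $\tr_{\pi'}\nabla^2\psi(x_0')$ are nonnegative, and their sum is at least $\mu^2/A$.
\item[(A4)] $\nabla^2\phi(\kappa,\kappa)\ge A^{-1}(\nu^2-\mu^2)\abs\kappa^2-A\nu^2\abs{\nabla\phi\cdot\kappa}^2$ for all $\kappa\in\Rs^d$.
\item[(A5)] $\norm W_\infty+\log(2/\mu)\,\Gamma(\mu,\nu)\norm W_{L^p(\mathcal B)}\le\varepsilon$, where $\mathcal B$ is the union of the balls of radius $20R/\mu$ about $x_0$ and $x_0'$.
\end{itemize}
\end{definition}

\begin{theorem}[Local Theorem]\label{thm:local}
For every $A\ge1$ there are $R,Z,C\ge1$ and $\varepsilon>0$ with the following property. If $X_0$ is admissible and $U\in H^1(\Cl_{8R}(X_0))$, then
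\begin{equation*}
\Nn(X_0)\le\frac12\sup_{X\in\Cl_{4R}(X_0)}\Nn(X)+C\sum_{i=1,2}\norm{\Theta_{X_0}^{-1/2}(\chi_R^{X_0}Y_i)}_2.
\end{equation*}
\end{theorem}

\subsection{Adapted Weights}

Condition (A5) calls for a large curvature wherever $W$ concentrates. On the other hand, the estimates lose a factor $e^{\max\psi-\min\psi}$. So we add curvature only where it is needed. This is cheap, because (A3) does not require convexity: it is satisfied by $\abs x^\sigma$ for every small $\sigma>0$.

Let $\alpha=\frac p2(1-\vartheta)=\frac p2-\frac{d+2}4$. The lower bound for $s$ in \eqref{eq:range} says exactly that
\begin{equation*}
10\sigma:=\min\{1,\ sp-d,\ sp-d-\alpha+1\}>0.
\end{equation*}
Hence $\tau^{d-sp}t^{\alpha-1}\le\tau^{-10\sigma}$ for $1\le t\le\tau$.

Let $1\le m\le\tau$; this will be the size of $\psi$. Define the nondecreasing doubling function
\begin{equation*}
\omega(b):=\Gamma\big(b^{-1},\max\{b^{-1},m^{-\frac12}\}\big)^p=
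\begin{cases}
b^{2\alpha}&\text{for }b\le\sqrt m,\\
m^\alpha(b/\sqrt m)^{\alpha'}&\text{for }b\ge\sqrt m,
\end{cases}
\end{equation*}
where $\alpha'=\max\{0,\alpha-\frac{d+2}4\}$. Either $\alpha'=0$ or $\alpha'\le\alpha-1$. In both cases $\omega(\tau/\sqrt m)\le m\max\{m^{\alpha-1},\tau^{\alpha-1}\}$. Together with \eqref{eq:W}, this gives
\begin{equation}\label{eq:count}
\omega(b)\int W^p\le C\tau^{-10\sigma}\min\{b^2,m\}\qquad\text{for }1\le b\le\tau/\sqrt m.
\end{equation}

\begin{lemma}\label{lem:weight}
For large $\tau$ and $1\le m\le\tau$ there are smooth functions $\psi$ and $M$ that satisfy the following in $B_{10\tau}$.
\begin{itemize}
\item[(a)] $0\le\psi\le Cm$ and $m\tau^{-2}\le M\le2\tau^{-2\sigma}$.
\item[(b)] $\abs{\nabla\psi}\le C\min\{\sqrt{mM},\ m/\tau+\tau^{-2\sigma}\}$.
\item[(c)] $\abs{\nabla^2\psi}\le CM$, and $\tr_\pi\nabla^2\psi\ge\sigma^2M$ for every $2$-plane $\pi$.
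\item[(d)] $\abs{\nabla M}\le C\tau^{-\sigma/2}M^{3/2}$, and $\abs{\nabla^k\psi}\le C_k\tau^{-\sigma/2}M^{k/2}$ for $k\ge3$.
\item[(e)] If $\mu\ge M(x)^{1/2}$, $R\ge1$ and $\tau\ge\tau_0(R)$, then
\begin{equation*}
\omega(1/\mu)\int_{B(x,R/\mu)}W^p\le C_R\,\tau^{-\sigma}.
\end{equation*}
\end{itemize}
\end{lemma}
\begin{proof}
Let $b$ be a dyadic number in $[1,\tau/\sqrt m]$. A dyadic cube $Q$ of side $b$ is \emph{heavy} if $\omega(b)\int_QW^p>\tau^{-\sigma}$. By \eqref{eq:count}, the number of heavy cubes of side $b$ is
\begin{equation}\label{eq:heavy}
n_b\le C\tau^{-9\sigma}\min\{b^2,m\}.
\end{equation}
Cover them by a family $\mathcal Q_b$ of dyadic cubes $Q$, with sides $l_Q\ge b$ and centers $c_Q$, chosen to minimize $\sum l_Q^2$. By minimality, for every dyadic cube $Q'$,
\begin{equation}\label{eq:cover}
\sum_{Q\in\mathcal Q_b}l_Q^2\le n_bb^2\qquad\text{and}\qquad\sum_{Q\in\mathcal Q_b,\ Q\subset Q'}l_Q^2\le l_{Q'}^2.
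\end{equation}
For $Q\in\mathcal Q_b$ define
\begin{equation*}
r_Q(x)=(\abs{x-c_Q}^2+l_Q^2)^{\frac12},\qquad\psi_Q=\tau^\sigma\,\frac{l_Q^2}{b^2}\Big(\frac{r_Q}{l_Q}\Big)^\sigma.
\end{equation*}
Summing over all $b$ and all $Q\in\mathcal Q_b$, we set
\begin{equation*}
\psi=\frac m{\tau^2}\abs x^2+\sum\psi_Q,\qquad M=\frac m{\tau^2}+\sum\psi_Qr_Q^{-2}.
\end{equation*}

We have $\abs{\nabla^k\psi_Q}\le C_k\psi_Qr_Q^{-k}$, and
\begin{equation*}
\nabla^2\psi_Q=\sigma\psi_Qr_Q^{-2}\big(I-(2-\sigma)r_Q^{-2}(x-c_Q)\otimes(x-c_Q)\big).
\end{equation*}
This gives (c). Since $\psi_Q\ge\tau^\sigma$, we have $r_Q^{-2}\le\tau^{-\sigma}M$, and (d) follows in all of $\Rs^d$.

In $B_{10\tau}$ we have $1\le r_Q\le C\tau$, so $\psi_Q\le C\tau^{2\sigma}l_Q^2b^{-2}$. Thus $\sum\psi_Q\le m$, by \eqref{eq:heavy} and \eqref{eq:cover}. This bounds $\psi$, and Cauchy--Schwarz gives $\abs{\nabla\psi}\le C\sqrt{mM}$.

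Next fix $b$, a point $x$ and a dyadic number $r$. The cubes of $\mathcal Q_b$ with $r_Q(x)\sim r$ lie in a bounded number of dyadic cubes of side $\sim r$. By \eqref{eq:cover}, their contribution to $\sum\psi_Qr_Q^{-1}$ is at most
\begin{equation*}
C\tau^{2\sigma}b^{-2}r^{-1}\min\{r^2,n_bb^2\}\le C\tau^{2\sigma}b^{-1}\sqrt{n_b}\le C\tau^{-\frac52\sigma}.
\end{equation*}
There are $O(\log^2\tau)$ pairs $(b,r)$, so $\sum\psi_Qr_Q^{-1}\le\tau^{-2\sigma}$. This completes (a) and (b).

In (e) we may assume, by monotonicity, that $\mu=M(x)^{1/2}$. Take the dyadic $b$ with $b\le1/\mu<2b$. By (d), $M\sim b^{-2}$ on every cube of side $b$ that meets $B(x,R/\mu)$. On a heavy cube of side $b$, however, $M\ge c\tau^\sigma b^{-2}$. So none of these $O(R^d)$ cubes is heavy.
\end{proof}

With this $\psi$ we always take $\mu^2=M(x)+M(x')$. Let $0<\delta\le\sigma/(7p)$. We use two kinds of $\phi$.
\begin{itemize}
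\item \emph{Linear.} Here $\phi=\theta\cdot(x-x')$ with $\abs\theta=1$. We take $\nu=\mu$ and $m=\tau^{1-2\delta}$.
\item \emph{Radial.} Here $\phi=-g(t)$ with $t=\log(\tau/\abs{x-x'})$. We assume that $j:=g'>0$ and $\abs{g^{(k)}}\le C_kg'$ for $k\ge2$. Then $\ell=j/\abs{x-x'}$, and we take $\nu^2=\mu^2+\ell^2/j$. We require $m_0\le m\le\tau^{1-2\delta}$, and we consider only the points where
\begin{equation}\label{eq:radial}
\tau^{-\delta}\le\ell\le\tau^\delta\qquad\text{and}\qquad m/\varepsilon_1\le j\le m\tau^\delta.
\end{equation}
\end{itemize}

\begin{lemma}\label{lem:admissible}
There is $A$, depending only on $d$, $\sigma$ and the $C_k$, with the following property. Let $R$ and $\varepsilon$ be given by Theorem~\ref{thm:local}. If $\varepsilon_1$ is small and $m_0$ and $\tau$ are large, then in both cases every point under consideration with $\abs x,\abs{x'}\le8\tau$ is admissible. Its cell $\Cl_{8R}$ has diameter at most $\tau/2$, and in the radial case $t$ varies by less than $1$ on that cell.
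\end{lemma}
\begin{proof}
In the linear case we read $1/j=0$. The diameter of the cell is at most $CR\tau/\sqrt m$. By (d), $M(x)$ and $M(x')$ are nearly constant on it. In the radial case $t$ varies by $O(R/\sqrt j)$ on the cell, so $j$, $\ell$ and $\nu$ are nearly constant as well.

A radial $\phi$ satisfies $\abs{\nabla^k\phi}\le C_k'j^{1-k/2}(\ell/\sqrt j)^k$. Its Hessian has the eigenvalue $\ell^2/j$ on the orthogonal complement of $\nabla\phi$. With (c) and (d), this gives (A2), (A3) and (A4).

Before the dilation by $\ell$, condition (A1) asks that the following two quantities be small. By (a) and (b), they are:
\begin{equation*}
\frac\nu\ell\le C\tau^{\delta-\sigma}+\frac1{\sqrt j},\qquad
\frac{\abs{\nabla\psi}\,\nu}{\ell\mu}\le\frac{\abs{\nabla\psi}}\ell+\frac{\abs{\nabla\psi}}{\mu\sqrt j}\le C\tau^{-\delta}+C\sqrt{\frac mj}.
\end{equation*}

We turn to (A5). In both cases $\nu\ge\tau^{-2\delta}\max\{\mu,m^{-1/2}\}$, and so $\Gamma(\mu,\nu)\le\tau^{2\delta}\omega(1/\mu)^{1/p}$. The dilation by $\ell$ multiplies $\Gamma$, $\norm W_\infty$ and $\norm W_{L^p(\mathcal B)}$ by at most $\tau^\delta$, $\tau^{2\delta}$ and $\tau^{3\delta}$ respectively. By (e) and \eqref{eq:W}, the left side of (A5) is at most $C_R\tau^{6\delta-\sigma/p}\log\tau$, which tends to zero.
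\end{proof}

\subsection{End of the Proof}

\begin{proof}[Proof of Theorem~\ref{thm:carleman}]
For bounded $y$ the estimate follows from the coercivity of $L_\gamma$. Let $y=\tau\theta$ with $\abs\theta=1$ and $\tau$ large, and dilate by $\tau$. We use the linear weight with $\delta=\sigma/(7p)$, and we take
\begin{equation*}
\gamma_1=\gamma,\qquad\gamma_2(x')=\gamma(-x'),\qquad U(x,x')=u(x)u(-x').
\end{equation*}
On the region $\abs x,\abs{x'}\le4\tau$ the function $\Nn$ is bounded, and it vanishes unless $\abs x,\abs{x'}\le3\tau$. So we can take the supremum in Theorem~\ref{thm:local} and absorb the first term on the right.

We have $\Theta_X\ge c\tau^{-1}\japan\Xi^2$, $0\le\psi\le Cm$ and $\abs{\nabla\psi}\le1$. Covering the support of $U$ by $O(\tau^{2d})$ unit balls, we find
\begin{equation*}
\norm{e^{\theta\cdot x}u}_2^2\le C\norm V_2\le\tau^Ce^{Cm}\norm{e^{\theta\cdot x}u}_2\norm{e^{\theta\cdot x}L_\gamma u}_{H^{-1}}.
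\end{equation*}
Undoing the dilation costs a power of $\tau$. The energy identity gives
\begin{equation*}
\norm{e^{y\cdot x}u}_{H^1}\le C\tau\norm{e^{y\cdot x}u}_2+C\norm{e^{y\cdot x}L_\gamma u}_{H^{-1}}.
\end{equation*}
Since $m=\tau^{1-2\delta}$, the theorem follows with $\rho=1-\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
Let $h(t)=\log\sup_{\abs{x-x'}=e^{-t}}\abs K$, so that $h(t)\le Ce^{\beta t}$ for $t\ge0$. Fix $\delta=\min\{\frac\sigma{7p},\frac1{4+4\beta}\}$. We shall choose $\varepsilon_1$ small and then $J$ large. Suppose that $h(t)-Jt$ is not bounded above.

\emph{Choice of the scale.} For $0<\zeta\le1$ let
\begin{equation*}
g_0(t)=Jt+\zeta e^{2\beta t},\qquad S=\sup_{t\ge0}(h-g_0)<\infty,
\end{equation*}
and choose $t_0$ with $(h-g_0)(t_0)\ge S-1$. Both $S$ and $t_0$ tend to infinity as $\zeta\to0$, and we take $\zeta$ small. Let $\tau=g_0'(t_0)e^{t_0}$. Then $t_0\le\log\tau\le(2+2\beta)t_0$, and hence $g_0'(t_0)\le\tau^{1-2\delta}$. Set
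\begin{gather*}
g(t)=g_0(t)+\frac12\int_{t_0}^tg_0'(t')\tanh(t'-t_0)\,dt',\qquad t_1=\frac{\delta t_0}{4+8\beta},\\
I=\{\abs{t-t_0}\le t_1+2\},\qquad j_-=\min_Ig_0'\ge J,\qquad m=\tfrac12\varepsilon_1j_-.
\end{gather*}
Then $g\ge g_0$ and $\frac12g_0'\le g'\le\frac32g_0'$. Also $\abs{g^{(k)}}\le C_kg'$, with constants that depend only on $\beta$.

We dilate by $\tau$, use the radial weight given by $g$, and take $U(X)=K(X/\tau)$. For $t\in I$ we have
\begin{equation*}
\ell=\frac{g'(t)}{g_0'(t_0)}e^{t-t_0},\qquad\frac{j_-}2\le j\le Ce^{4\beta t_1}j_-,
\end{equation*}
so \eqref{eq:radial} holds. Moreover $m_0\le m\le\tau^{1-2\delta}$ if $J$ is large.

\emph{A maximum principle.} Consider the sets
\begin{equation*}
\mathcal O=\{\abs x\le3\tau,\ \abs{t-t_0}\le t_1\},\qquad\mathcal O'=\{\abs x\le4\tau,\ \abs{t-t_0}\le t_1+1\}.
\end{equation*}
By Lemma~\ref{lem:admissible} every point of $\mathcal O'$ is admissible, and the cells of points of $\mathcal O$ lie in $\mathcal O'$. On balls of radius $1/\ell$ the weight $\Phi$ varies by $O(1)$. Local boundedness and Caccioppoli's inequality, in each variable, therefore give
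\begin{equation}\label{eq:pointwise}
\tau^{-C}e^{\Phi(X)}\abs{U(X)}\le\Nn(X)\le\tau^C\sup_{\Cl_{8R}(X)}e^\Phi\abs U\qquad\text{for }X\in\mathcal O',
\end{equation}
where $C$ depends only on $d$. Since $Y_1=Y_2=0$, Theorem~\ref{thm:local} implies
\begin{equation}\label{eq:maximum}
\sup_{\mathcal O}\Nn\le\sup_{\mathcal O'\setminus\mathcal O}\Nn.
\end{equation}

\emph{The contradiction.} Let $X$ lie in the cell of a point of $\mathcal O'\setminus\mathcal O$. Then $t\in I$, and either $\abs x>\tau$ or $\abs{t-t_0}\ge t_1-1$. If $\abs x>\tau$, then $K=G_2$, and
\begin{equation*}
e^\phi\abs U\le Ce^{(d-2)t-g_0(t)}\le C\exp\Big(-\frac{Jt_0}4-\frac{j_-}{2\beta}\Big).
\end{equation*}
If $\abs{t-t_0}\ge t_1-1$, then
\begin{equation*}
e^\phi\abs U\le e^{S-(g-g_0)(t)}\le e^{S-t_1j_-/8}.
\end{equation*}
In both cases $e^\phi\abs U\le Ce^{S-c(Jt_0+j_-)}$, where $c>0$ depends only on $\beta$ and $\delta$.

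On the other hand, $e^\phi\abs U\ge e^{S-2}$ at some point with $t=t_0$. By the first of the two bounds, this point belongs to $\mathcal O$. Since $0\le\psi\le Cm$, the inequalities \eqref{eq:pointwise} and \eqref{eq:maximum} yield
\begin{equation*}
c(Jt_0+j_-)\le C(\log\tau+m)\le C\big((2+2\beta)t_0+\varepsilon_1j_-\big).
\end{equation*}
This is false if $\varepsilon_1$ is small and $J$ is large.
\end{proof}

\section{The Local Theorem}\label{sec:local}

It remains to prove Theorem~\ref{thm:local}. The inequality is invariant under dilations, so we assume that $\ell(X_0)=1$, and we drop $X_0$ from the notation. The constants $C$ depend only on $d$, $p$ and $A$, while $C_R$ may also depend on $R$. We choose first $R$ large, then $Z$ large, and finally $\varepsilon$ small. In particular $Z\nu$ and $C_R\nu$ are as small as we please.

By (A1) we have $\frac12\le\abs{y_i}\le2$ and $\abs{y_1+y_2}\le\mu/\nu$. We also have
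\begin{gather}
p_-=(i\kappa-y_1-y_2)\cdot(i\eta-y_1+y_2),\label{eq:factor}\\
\lambda(\abs{p_1}+\abs{p_2})\le2\Theta,\qquad Z\nu\lambda\japan\Xi^2\lesssim\Theta\lesssim\japan\Xi^2.\label{eq:Theta}
\end{gather}
Let $P_1=e^\Phi\Delta_xe^{-\Phi}$, $P_2=e^\Phi\Delta_{x'}e^{-\Phi}$ and $P_\pm=P_1\pm P_2$. We use the norms
\begin{equation*}
\norm v_+=\norm{\Theta^{\frac12}v}_2,\qquad\norm v_-=\norm{\Theta^{-\frac12}v}_2,\qquad n(u)=\nu\norm{\lambda\japan\Xi u}_2.
\end{equation*}
By \eqref{eq:Theta}, $Zn(u)\le C\norm{\Theta u}_2$.

\subsection{Slow Multipliers}

For $h=(h_1,h_2)\in\Rs^{2d}$, let $\Xi_h$ be the point obtained from $\Xi$ by adding $(\mu h_1,\nu h_2)$ to $(\kappa,\eta)$. Under this shift:
\begin{itemize}
\item $\lambda$ changes by at most $\nu\abs h\lambda$;
\item $p_+$ changes by at most $C\japan h^2\nu\japan\Xi$;
\item $p_-$ changes by at most $C\japan h^2\nu\lambda\japan\Xi$, because of \eqref{eq:factor}.
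\end{itemize}
Hence the relative change of each of $\Theta$, $\lambda$ and $\japan\Xi$ is at most $CZ^{-1}\japan h^3$. We call $\fw$ \emph{slow} if it is a product of powers of these three symbols, with exponents in $[-1,1]$. Then $\abs{\fw(\Xi_h)/\fw(\Xi)-1}\le CZ^{-1}\japan h^9$.

For $g(X)=\tilde g(\mu z,\nu w)$, let $[g]=\int\abs{\widehat{\tilde g}(h)}\japan h^{18}\,dh$. Writing $g$ as a superposition of exponentials, we get for slow $\fw$ and $\fw'$
\begin{equation}\label{eq:slow}
\norm{\fw(gu)}_2\le C[g]\norm{\fw u}_2,\qquad\norm{\fw'[\fw,g]u}_2\le CZ^{-1}[g]\norm{\fw'\fw u}_2.
\end{equation}
Note that $[\chi_R]\le C$ uniformly in $R\ge1$.

An \emph{error} of the first or second kind, of size $B$, is an operator of the form
\begin{equation*}
\mathcal E=\mu g_0+\mu g_1\cdot\nabla_w+\nu g_2\cdot\nabla_z\qquad\text{or}\qquad\mathcal E'=\nu g_0+\nu g_1\cdot\nabla_X
\end{equation*}
respectively, where $[g_k]\le B$. By \eqref{eq:slow}, for $\fw=1$ or $\fw=\Theta^{-1/2}$,
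\begin{equation}\label{eq:errors}
\norm{\fw\mathcal Eu}_2+\norm{\fw\lambda\mathcal E'u}_2+Z\norm{[\fw,\mathcal E]u}_2\le CB\,n(\fw u).
\end{equation}

By (A2), on $\Cl_{8R}$ we can write
\begin{equation}\label{eq:gradients}
\nabla_z\Phi=y_1+y_2+\mu g,\qquad\nabla_w\Phi=y_1-y_2+\nu g',
\end{equation}
where $g$ and $g'$ have $d+29$ derivatives bounded by $C_R$ in the variables $(\mu z,\nu w)$. Since $P_-=(\nabla_z-\nabla_z\Phi)\cdot(\nabla_w-\nabla_w\Phi)$ and $\nu\abs{y_1+y_2}\le\mu$, we obtain two facts.
\begin{itemize}
\item The operators $\mathcal E_-:=\chi_{4R}(P_--p_-)$ and $\mathcal E_+:=\chi_{4R}(P_+-p_+)$ are errors of the first and second kind respectively, of size $C_R$.
\item For $\chi=\chi_R$ or $\chi_{2R}$, the commutators $[P_-,\chi]$ and $[P_+,\chi]$ are errors of the first and second kind respectively, of size $C/R+C_R\nu\le C/R$.
\end{itemize}

\subsection{An Ultrahyperbolic Carleman Estimate}

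\begin{lemma}\label{lem:L2}
If $u\in H^2$ is supported in $\Cl_{4R}$, then
\begin{equation*}
n(u)\le C\norm{P_-u}_2+C\nu\norm{\Theta u}_2.
\end{equation*}
\end{lemma}
\begin{proof}
Write $\Box=\Delta_x-\Delta_{x'}$, and note that $\Box\Phi=\Delta\psi(x)-\Delta\psi(x')$. The symmetric and antisymmetric parts of $P_-$ are
\begin{align*}
\mathsf S&=\Box+\abs{\nabla_x\Phi}^2-\abs{\nabla_{x'}\Phi}^2,\\
\mathsf A&=-2\nabla\phi\cdot\nabla_z-2\nabla\psi(x)\cdot\nabla_x+2\nabla\psi(x')\cdot\nabla_{x'}-\Box\Phi.
\end{align*}
For a function $f$, set
\begin{equation*}
\mathsf Q(f)=\nabla^2\phi(\nabla_zf,\nabla_z\bar f)+\nabla^2\psi(x)(\nabla_xf,\nabla_x\bar f)+\nabla^2\psi(x')(\nabla_{x'}f,\nabla_{x'}\bar f).
\end{equation*}
Computing $[\mathsf S,\mathsf A]$ as for the Laplacian, we get
\begin{equation*}
\norm{P_-u}_2^2=\norm{\mathsf Su}_2^2+\norm{\mathsf Au}_2^2+\int4\mathsf Q(u)+\big(4\mathsf Q(\Phi)-\Box^2\Phi\big)\abs u^2.
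\end{equation*}

By (A1) and (A2), $\nu\norm{\nabla\phi\cdot\nabla_zu}_2\le\nu\norm{\mathsf Au}_2+C\varepsilon\mu\norm u_{H^1}$ and $\nu\abs{\nabla_z\Phi}\le2\varepsilon\mu$. So by (A4), the terms that contain $\nabla^2\phi$ contribute at least
\begin{equation*}
c(\nu^2-\mu^2)\norm{\nabla_zu}_2^2-C\nu^2\norm{\mathsf Au}_2^2-C\varepsilon^2\mu^2\norm u_{H^1}^2.
\end{equation*}

In the remaining terms we discard $\Box^2\Phi$, and we freeze $\nabla^2\psi$ and $\nabla\Phi$ at $X_0$. This costs $C_R\varepsilon\mu^2\norm u_{H^1}^2$. What is left is four times the quadratic form with symbol
\begin{equation*}
\mathfrak q=\nabla^2\psi(x_0)(\xi,\xi)+\nabla^2\psi(x_0)(y_1,y_1)+\nabla^2\psi(x_0')(\xi',\xi')+\nabla^2\psi(x_0')(y_2,y_2).
\end{equation*}
If $p_1=0$, then $\xi$ and $y_1$ are orthogonal and have the same length, and likewise if $p_2=0$. Thus (A3) gives $\mathfrak q\ge c\mu^2$ in a fixed neighborhood of $\{p_1=p_2=0\}$. Outside this neighborhood $\abs{p_1}+\abs{p_2}\gtrsim\japan\Xi^2$. Since $\mu\le\nu\lambda$, it follows from \eqref{eq:Theta} that
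\begin{equation*}
\mathfrak q\ge c\mu^2\japan\Xi^2-C\mu^2(\abs{p_1}+\abs{p_2})^2\ge c\mu^2\japan\Xi^2-C\nu^2\Theta^2.
\end{equation*}

For small $\varepsilon$ we conclude that
\begin{equation*}
\mu\norm u_2+\nu\norm{\nabla_zu}_2\le C\norm{P_-u}_2+C\nu\norm{\Theta u}_2.
\end{equation*}
The left side controls $\nu\norm{\lambda u}_2$, and $\lambda\japan\Xi\lesssim\lambda+\Theta$.
\end{proof}

\begin{lemma}\label{lem:half}
If $v\in H^1$ is supported in $\Cl_{2R}$, then
\begin{equation*}
\norm v_+\le CZ\norm{P_-v}_-+C\norm{\lambda P_+v}_-.
\end{equation*}
\end{lemma}
\begin{proof}
Let $u=\Theta^{-1/2}v\in H^2$. Since $(1-\chi_{2R})u=[\Theta^{-1/2},\chi_{2R}]v$, the second bound in \eqref{eq:slow} gives $n((1-\chi_{2R})u)\le CZ^{-1}n(u)$. Moreover,
\begin{equation*}
P_-(\chi_{2R}u)=\chi_{2R}\big(\Theta^{-\frac12}P_-v+[\mathcal E_-,\Theta^{-\frac12}]v\big)+[P_-,\chi_{2R}]u.
\end{equation*}
We apply Lemma~\ref{lem:L2} to $\chi_{2R}u$ and use \eqref{eq:errors} to get
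\begin{equation*}
n(u)\le C\norm{P_-v}_-+\Big(\frac CR+\frac{C_R}Z\Big)n(u)+C\nu\norm v_+.
\end{equation*}
The middle term can be absorbed. Next, $p_\pm v=P_\pm v-\mathcal E_\pm v$. By the definition of $\Theta$ and \eqref{eq:errors},
\begin{align*}
\norm v_+&\le\norm{p_-u}_2+\norm{\lambda p_+u}_2+Zn(u)\\
&\le\norm{P_-v}_-+\norm{\lambda P_+v}_-+(Z+C_R)\,n(u).
\end{align*}
Since $Z\ge C_R$ and $Z\nu$ is small, the two inequalities prove the lemma.
\end{proof}

\subsection{The Rough Terms}

We now compare $Y_i$ with $P_iV$.

\begin{lemma}\label{lem:rough}
For $i=1,2$ we have $\norm{\chi_R(Y_i-P_iV)}_-\le C_R\,\varepsilon\norm{\chi_{2R}V}_+$.
\end{lemma}
\begin{proof}
The two cases are symmetric, so take $i=1$ and drop the index. Let $v=\chi_{2R}V$, let $v'$ be $\chi_R$ times a test function, and let $y=\nabla_x\Phi$. A direct computation gives
\begin{multline*}
\langle P_1V-Y_1,v'\rangle=\int(\Delta a^\flat+\abs{\nabla a^\flat}^2)\,v\bar v'\\
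+\int(e^{2a^\sharp}-1)\big(\nabla_xv-(y+\nabla a^\flat)v\big)\cdot\big(\nabla_x\bar v'+(y-\nabla a^\flat)\bar v'\big).
\end{multline*}
By duality and \eqref{eq:slow}, it suffices to bound this by $C_R\varepsilon\norm v_+\norm{v'}_+$.

The expression is a finite sum of integrals $\int h(x)f\bar f'$. Here $f$ is $v$, or a component of $\nabla_xv$ or of $yv$, and $f'$ is related to $v'$ in the same way. We may insert a cutoff in $x$ and replace $W$ by its restriction to $\mathcal B$. Then each coefficient $h$ is of one of two types:
\begin{itemize}
\item \emph{quadratic}, with $\abs h\le CW^2$;
\item \emph{linear}, with $h=\dv\mathbf h$ and $\abs h+\abs{\mathbf h}\le CW$.
\end{itemize}

Let $\mathfrak t=\Theta\japan\Xi^{-2}$, so that $\mu\le\nu\lambda\lesssim\mathfrak t\lesssim1$. By \eqref{eq:slow}, $\norm{\mathfrak t^{1/2}f}_2\le C_R\norm v_+$, and similarly for $f'$. So we normalize $\norm{\mathfrak t^{1/2}f}_2=\norm{\mathfrak t^{1/2}f'}_2=1$, and we must show that $\abs{\int hf\bar f'}\le C\varepsilon$. For dyadic $t$, let $f_t$ be the projection of $f$ to the frequencies where $t\le\mathfrak t<2t$. Then $\norm{f_t}_2\le t^{-1/2}$.

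We claim that, if $t$ is below a small constant $c_0$, then
\begin{equation}\label{eq:TS}
\norm{Wf_t}_2\le Ct^\vartheta\norm W_p\norm{f_t}_2.
\end{equation}
Let $\frac1q=\frac12-\frac1p$. We apply H\"older's inequality in $x$, Plancherel's theorem in $x'$, and Minkowski's inequality. The claim then reduces to the bound $\norm g_q\le Ct^\vartheta\norm g_2$, for functions $g$ on $\Rs^d$ whose frequencies lie in a section $\{\xi\mid\mathfrak t(\xi,\xi')<2t\}$. We split the section in two.

Where $\abs{p_1}+\abs{p_2}>\frac1{100}$ we have $\mathfrak t\gtrsim\lambda$, so $\abs{\xi+\xi'}\le Ct$. Bernstein's inequality gives the factor $t^{d/p}\le t^\vartheta$.

In the rest of the section $\abs{p_1(\xi)-p_2(\xi')}\le Ct$. So $\xi$ lies within $Ct$ of a $(d-2)$-sphere of radius $\sim1$, contained in a hyperplane orthogonal to $y_1$. The Tomas--Stein inequality \cite{Tom}, \cite[Ch.~IX]{Ste} states that the extension operator of $S^{d-2}\subset\Rs^{d-1}$ maps $L^2$ to $L^{2d/(d-2)}$. Integrating over the radii gains $t^{1/2}$, and Bernstein's inequality in the direction $y_1$ gains $t^{1/d}$. Thus $\norm g_{2d/(d-2)}\le Ct^{\frac12+\frac1d}\norm g_2$. Since $p>d$, interpolation with $L^2$ gives the factor $t^\vartheta$, and \eqref{eq:TS} is proved.

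For the boundedly many $t\ge c_0$ we use $\norm{Wf_t}_2\le\norm W_\infty\norm{f_t}_2$ instead. Since $\vartheta<1$, we have
\begin{equation}\label{eq:sum}
\sum_{\mu\lesssim t\lesssim1}t^{\vartheta-\frac12}\max\{t,\nu\}^{-\frac12}\le C\log(2/\mu)\,\Gamma(\mu,\nu).
\end{equation}
By \eqref{eq:TS}, \eqref{eq:sum} and (A5), $\norm{Wf}_2+\norm{Wf'}_2\le C\varepsilon$. This settles the quadratic terms.

For a linear term consider $\int hf_t\bar f'_{t'}$, where by symmetry $t\le t'$. The pairs with $t\ge c_0$ contribute $O(\norm W_\infty)$. For the others we apply \eqref{eq:TS} to $f_t$.

There is a further gain when $t'\le c\nu$, because then $\abs\kappa\le Ct'/\nu$ on both Fourier supports. Since $\mathbf h$ depends only on $x$, we have $h=\nabla_z\cdot\mathbf h$, and
\begin{equation*}
\int hf_t\bar f'_{t'}=-\int\mathbf h\cdot\big(\nabla_zf_t\,\bar f'_{t'}+f_t\nabla_z\bar f'_{t'}\big).
\end{equation*}
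The bound \eqref{eq:TS} applies to $\nabla_zf_t$ as well. So for all $t<c_0$ and $t'\ge t$,
\begin{equation*}
\Big|\int hf_t\bar f'_{t'}\Big|\le C\norm W_p\,t^{\vartheta-\frac12}\,(t')^{-\frac12}\min\{1,t'/\nu\}.
\end{equation*}
Summing over $t'\ge t$ produces the terms of \eqref{eq:sum}, and (A5) finishes the proof.
\end{proof}

\subsection{End of the Proof}

We apply Lemma~\ref{lem:half} to $v=\chi_RV$, and we write
\begin{equation*}
P_\pm v=\chi_RP_\pm V+[P_\pm,\chi_R](\chi_{2R}V).
\end{equation*}
By \eqref{eq:errors}, the commutators contribute at most
\begin{equation*}
\frac{CZ}R\,n\big(\Theta^{-\frac12}(\chi_{2R}V)\big)\le\frac CR\norm{\chi_{2R}V}_+.
\end{equation*}
With Lemma~\ref{lem:rough} we arrive at
\begin{equation}\label{eq:almost}
\Nn(X_0)\le\Big(\frac CR+C_RZ\varepsilon\Big)\norm{\chi_{2R}V}_++CZ\sum_{i=1,2}\norm{\chi_RY_i}_-.
\end{equation}

Let $X\in\Cl_{4R}$. By \eqref{eq:gradients}, the symbols $p_\pm^X$ frozen at $X$ satisfy
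\begin{equation*}
\abs{p_-^X-p_-}+\lambda\abs{p_+^X-p_+}\le C_R\nu\lambda\japan\Xi\le C_RZ^{-1}\Theta.
\end{equation*}
The values of $\ell$, $\mu$ and $\nu$ at $X$ and at $X_0$ are comparable. Hence $\Theta\le C\Theta_X$ once $Z$ is large.

Finally, split $\chi_{2R}$ into a bounded number of bumps $g_k$ with $[g_k]\le C$, each supported in a translate of $\Cl_{R/4}$ centered at some $X_k\in\Cl_{4R}$. Then $g_k=g_k\chi_R^{X_k}$, and \eqref{eq:slow} gives
\begin{equation*}
\norm{\chi_{2R}V}_+\le C\sum_k\Nn(X_k)\le C\sup_{\Cl_{4R}}\Nn.
\end{equation*}
This constant does not depend on $R$ or $Z$. We insert the bound into \eqref{eq:almost}, and our choice of $R$, $Z$ and $\varepsilon$ makes the resulting coefficient at most $\frac12$. This proves Theorem~\ref{thm:local}, and with it Theorem~\ref{thm:main}.

\subsubsection{Additional Remarks}

We do not claim that \eqref{eq:range} is optimal. Bounded functions in $W^{1,q}$ belong to $W^{s,p}$ when $s<1$ and $sp<q$, so the examples of \cite{Sharp} show that uniqueness fails for $sp<2$. One would like to prove uniqueness in $W^{s,p}\cap L^\infty$ whenever $sp>2$, at least for $s>\frac12$. We have neither proved nor disproved this.

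The two restrictions in \eqref{eq:range} come from \eqref{eq:heavy}, since a weight of size $m$ can accommodate about $m$ heavy cubes. For bounded $m$ there must be none, and this is the condition $sp>d$. For $m$ close to $\tau$ there must be fewer than $\tau$ heavy cubes of side $\sqrt\tau$, and this is the condition $s>\frac12+\frac{3(d-2)}{4p}$.

Our notion of heavy cube is uniform in the direction of the weight. Averaging over directions, as in \cite{Hab,HKL,PV}, might lower the second threshold. The difficulty is that the relevant direction is determined by the place where $\Nn$ is largest, and that place moves when $\psi$ is modified.

\subsection*{Notations}

\begin{itemize}
\item $a\lesssim b$ means $a\le Cb$, and $a\sim b$ means $a\lesssim b\lesssim a$. Outside Section~\ref{sec:local}, constants may depend on the conductivities, but never on $\tau$ or $m$.
\item $\japan x=(1+\abs x^2)^{1/2}$. The ball with center $x$ and radius $r$ is $B(x,r)$, and $B_r=B(0,r)$.
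\item A function of $\Xi$, such as $\Theta$, $\lambda$ or $p_\pm$, also denotes the corresponding Fourier multiplier.
\item $\nabla\phi$ and $\nabla^2\phi$ are the derivatives of $\phi$ as a function on $\Rs^d$, evaluated at $x-x'$. The trace of a quadratic form restricted to the plane $\pi$ is $\tr_\pi$.
\item $W^{s,p}$ is the Sobolev--Slobodeckij space. For $0<s<1$ its elements satisfy $\norm{a(\cdot+h)-a}_p\le C\abs h^s$, and for $sp>d$ they are H\"older continuous with exponent $s-\frac dp$.
\end{itemize}

\end{document}
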